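\documentclass{amsart}
\usepackage{amssymb,amsmath,stmaryrd}

\newcommand\RE{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\GG{\mathbb{G}}
\renewcommand\div{\mathop{\rm div}\nolimits}
\newcommand\pt{\partial_t}
\newcommand\ps{\partial_s}
\newcommand\rf{\rho^{\rm f}}
\newcommand\rs{\rho^{\rm s}}
\newcommand\Xr{X_{\rm r}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\sM{\mathsf{M}}
\newcommand\sQ{\mathsf{Q}}
\newcommand\sT{\mathsf{T}}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{problm}{Problem}
\newtheorem{algo}{Algorithm}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Finite-time blow-up in FSI with an immersed structure]
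{Finite-time blow-up in two-dimensional FSI with an immersed thin-walled structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Error estimates for incompressible fluid-structure interaction presuppose that
the solution stays regular. We prove that this can fail, without external loads
and without contact, for a closed linearly elastic string with mass immersed in
a two-dimensional Navier--Stokes fluid. For all positive densities, viscosity
and stiffness, every configuration at rest is approximated in the energy norm by
smooth data whose solution blows up in finite time. Given any $\ell>0$, the data
can be chosen so that the velocity leaves $C^\ell$ and $H^{1+\ell}$ and the
interface leaves $C^{1,\ell}$, while the velocity remains bounded in $H^1$.

\smallskip\noindent
\emph{Keywords:} fluid-structure interaction, immersed boundary problem,
Lagrange multiplier, added mass, finite-time singularity.
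\end{abstract}
\maketitle

\section{Introduction}

Heart valves, capsules and sails are commonly modelled as thin elastic solids
moving inside a viscous fluid. They are simulated on unfitted meshes, by the
immersed boundary method \cite{Peskin} or by its variant with a Lagrange
multiplier \cite{BCG}. For the latter, Annese, Fern\'andez and Gastaldi
\cite{AFG} introduced energy stable splitting schemes. They proved error
estimates in the case of a fixed interface, assuming that the velocity belongs
to $H^1(0,T;H^{1+\ell})$ for some $\ell>0$. For a thick solid with a deforming
interface, Fern\'andez, Li and Olshanskii \cite{FLO} recently proved the
convergence of an unfitted method for as long as the solution is smooth and the
deformation is non-degenerate. Such results raise the question whether smooth
data guarantee this regularity, at least in two dimensions and before contact.

Several results point towards a positive answer. For a fluid beneath a beam that
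moves transversally, strong solutions are global if the beam is viscoelastic
\cite{GH}, and persist up to geometric degeneracy if it is purely elastic
\cite{SS}. For a \emph{massless} immersed string, solutions exist locally, and
globally near the circle, both in Stokes flow \cite{LT,MRS} and in
Navier--Stokes flow \cite{TW2}. In Stokes flow, a massless string that is
straight \cite{Tong} or not too far from circular \cite{TW1} stays regular
however unevenly it is stretched. The known singularities of related viscous
models, such as \cite{CCFGG,TaW}, are produced by contact.

Here we show that the answer is negative for the model of \cite{AFG}, in which
the string has mass. Theorem~\ref{th:main} holds for all values of the physical
parameters and in every container. Arbitrarily close in energy to any
configuration at rest, the equilibrium circle included, it provides smooth data
whose solution becomes singular in finite time. The stretch of the string
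vanishes at one point, the velocity gradient and the curvature become infinite,
and no contact occurs. The velocity stays bounded in $H^1$, but it can be made to
leave $H^{1+\ell}$ for any prescribed $\ell>0$. We know of no earlier example of
a singularity for this system.

The mechanism is inertial: neighbouring particles of the string catch up with
each other, as in the formation of a shock for the Burgers equation. We use a
very flat profile, following the observation of Oh and Pasqualotto \cite{OP}
that such profiles tolerate stronger dissipation. The main difficulty is that
the fluid load is a term of top order, with memory, which has to be evaluated on
a degenerating configuration. We control it in a strip of analyticity that
shrinks to the real line, in the spirit of the abstract Cauchy--Kovalevskaya
theorem \cite{Nir,Nis} and of its use for vortex sheets \cite{CO}. The
analyticity of the load is obtained by translating the Lagrangian label, a form
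of the parameter trick of \cite{Ang}. As a result, the fluid has to be estimated
only in $H^1$, around a Lipschitz curve. The solution is the limit of a
Dirichlet--Neumann iteration. As in partitioned computations \cite{CGN,FGG}, the
added mass needs a separate, implicit treatment.

Section~\ref{se:pb} states the coupled problem. Section~\ref{se:scheme}
describes the iteration, and Section~\ref{se:analysis} analyses it and proves
the blow-up theorem. Section~\ref{se:num} discusses the consequences for finite
element approximations.

\section{Problem setting and weak formulation}\label{se:pb}

Let $\Omega\subset\RE^2$ be a bounded Lipschitz domain and
$\Sigma=\RE/2\pi\mathbb Z$. The string is described by an embedding
$X(\cdot,t):\Sigma\to\Omega$ with image $\Sigma(t)$. The densities $\rf,\rs$,
the viscosity $\mu$ and the stiffness $\kappa$ are positive constants, and
$\boldsymbol\sigma^{\rm f}=-pI+\mu(\nabla u+\nabla u^\top)$. We fix a real
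analytic map $\Xr:\Sigma\to\RE^2$. The choice $\Xr=0$ gives the Hookean string.
If $\Xr$ parametrizes a reference curve, the elastic operator acts on the
displacement, as in \cite{AFG}.

\begin{problm}\label{pb:coupled}
Given $u(0)$ and $X(0)$, find $u$, $p$, $X$ and $\lambda$ such that:
\begin{itemize}
\item\textbf{Fluid}:
\[
\rf(\pt u+u\cdot\nabla u)=\div\boldsymbol\sigma^{\rm f},\quad\div u=0
\quad\text{in }\Omega\setminus\Sigma(t),\qquad u=0\quad\text{on }\partial\Omega.
\]
\item\textbf{Solid}:
\[
\rs\pt^2X-\kappa\,\ps^2(X-\Xr)=\lambda\quad\text{in }\Sigma.
\]
\item\textbf{Coupling}:
\[
u\circ X=\pt X,\qquad
\int_\Sigma\lambda\cdot w=-\int_{\Sigma(t)}
\llbracket\boldsymbol\sigma^{\rm f}n\rrbracket\cdot w\circ X^{-1}
\quad\text{for all smooth }w.
\]
\end{itemize}
\end{problm}

A solution is \emph{smooth} on a time interval if $X$ is $C^\infty$, each
$X(\cdot,t)$ is an embedding into $\Omega$, $u\in C(H^1_0(\Omega))$,
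$\pt u,p\in C(L^2(\Omega))$, and $u,p$ are $C^\infty$ in space and time on each
side of the interface and up to it. Smooth solutions satisfy
\[
\frac{d}{dt}\Big(\rf\int_\Omega|u|^2+\int_\Sigma\rs|\pt X|^2
+\kappa|\ps(X-\Xr)|^2\Big)+2\mu\int_\Omega|\nabla u|^2=0 .
\]

We write $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairings
on $\Omega$ and on $\Sigma$. They are extended \emph{bilinearly} to complex
functions. The norm of $L^2(\Omega)$ is $\|\cdot\|$, that of $H^a(\Sigma)$ is
$\|\cdot\|_a$, and $(x_1,x_2)^\perp=(x_2,-x_1)$. The spaces $C^a(B)$ are H\"older
spaces in time, with seminorm $[\,\cdot\,]_a$. For $t'<t$ we always write
\[
h=t-t',\qquad\Delta g=g(t)-g(t').
\]

We measure time in a unit $\vartheta$, velocity in the unit $1/\vartheta$, and
$p,\lambda$ in the unit $\mu/\vartheta$, and we set
\begin{equation}\label{eq:scale}
\varrho=\frac{\rf}{\mu\vartheta},\qquad
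k_1=\frac{\kappa\vartheta^2}{\rs},\qquad k_2=\frac{\mu\vartheta}{\rs}.
\end{equation}
Problem~\ref{pb:coupled} then takes the following form.

\begin{problm}\label{pb:weak}
Find $u,p,X,\lambda$ with $\div u=0$ and $u\circ X=V:=\pt X$ such that
\begin{equation}\label{eq:weak}
\left\{
\begin{aligned}
&\varrho(\pt u+u\cdot\nabla u,y)+(\nabla u,\nabla y)-(p,\div y)
+\langle\lambda,y\circ X\rangle=0\quad\forall y\in H^1_0(\Omega)^2,\\
&\pt V=k_1\ps^2(X-\Xr)+k_2\lambda .
\end{aligned}\right.
\end{equation}
\end{problm}

A large $\vartheta$ makes $\varrho$ small. It does not change the density ratio
$\varrho k_2=\rf/\rs$, on which we make no assumption.

\section{Construction scheme}\label{se:scheme}

We place the singularity at $t=0$ and write $\tau=-t$. The motion starts from
rest at $t=-1$. It is required to solve Problem~\ref{pb:weak} only on a final
interval $(-T,0)$, and the initial data will be read off at $t=-T/2$.

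\subsection{The reference motion}
Fix an integer $m\ge100$ and set
\[
\alpha=\frac1{8m},\qquad\beta=\frac12+\alpha .
\]
Let $\gamma:\Sigma\to\Omega$ be a real analytic embedding, oriented
counterclockwise. Let $q_0\ge0$ be an even trigonometric polynomial of mean one
whose only zero is $s=0$, of order $2m$, and let $\varphi_0(s)=\int_0^sq_0$. Take
a smooth $\chi:\RE\to[0,1]$ with $\chi=0$ for $t\le-1$ and $\chi=1$ for
$t\ge-1/2$. For $t\le0$ we define
\[
\varphi=\varphi_0+(1-\chi+\chi\tau)(s-\varphi_0),\qquad
X^0=\gamma\circ\varphi,\qquad q=\ps\varphi,\qquad\zeta=\pt\varphi/q .
\]
Thus $X^0$ slides along the fixed curve $\gamma(\Sigma)$, and $q(0,t)=\tau$ near
$t=0$.

For $|s|\le\pi$ and $-1\le t<0$, let $\delta=\tau^{4\alpha}+|s|$. We denote by
$\cS^a$ the class of functions $g$ with
\[
|\pt^i\ps^jg|\le C\delta^{a-j-2mi}\qquad(i+j\le3),
\]
normed by the best $C$. For derivatives of such a function, the range of $i+j$
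is reduced accordingly. By inspection,
\begin{equation}\label{eq:symb}
q\approx\delta^{2m},\qquad\ps X^0\in\cS^{2m},\qquad\pt X^0\in\cS^1,\qquad
q^{-1}\in\cS^{-2m},\qquad\zeta\in\cS^{1-2m}.
\end{equation}
The operator $P_tw=w\circ\varphi(\cdot,t)^{-1}$ passes from the label $s$ to the
parameter $x$ of $\gamma$. It satisfies
\begin{equation}\label{eq:chain}
\partial_xP_tw=P_t(q^{-1}\ps w),\qquad\pt(P_tw)=P_tDw,\qquad D:=\pt-\zeta\ps .
\end{equation}

\begin{lem}\label{le:P}
The operators $P_t$, $t\le0$, are uniformly bounded on $H^a(\Sigma)$ for
$a=-\frac14,0,\frac12$. Moreover,
\[
\|P_t(\zeta w)\|_0\lesssim\tau^{-1/2}\|w\|_0,\qquad
\|P_t\delta^{1-2m}\|_0\lesssim\tau^{6\alpha-1/2}.
\]
\end{lem}
\begin{proof}
The $L^2$ bounds follow from $dx=q\,ds$ and \eqref{eq:symb}. The transpose
$w\mapsto q\,(w\circ\varphi)$ is bounded on $L^2$ and on $H^1$, hence on
$H^{1/4}$. Finally, the mean of $q$ over any arc is comparable to its maximum
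there. Hence $q(s)q(s')|\varphi(s)-\varphi(s')|^{-2}\lesssim|s-s'|^{-2}$, with
distances taken in $\Sigma$. This bounds the Gagliardo seminorm of order
$\frac12$.
\end{proof}

\subsection{The space of unknowns}
Let $\sigma_0\in(0,1)$ be so small that $X^0$ and $\Xr$ extend holomorphically
beyond $|{\rm Im}\,s|\le2\sigma_0$, uniformly in $t$. We set
\[
\sigma(t)=\sigma_0\tau^{5\alpha},\qquad
\|w\|_{(t)}=\Big\|\sum_ke^{\sigma(t)|k|}\hat w_ke^{iks}\Big\|_0 .
\]
Constants hidden in $\lesssim$ may depend on $\sigma_0$. Since $m\ge100$, we have
$\sigma^{-5}\tau^{1/4}\lesssim1$ for $\tau\le1$. For $N=1,2,4,\dots$, let $w_N$ be
the part of $w$ with frequencies $N\le|k|<2N$; the mean is included in $w_1$. We
denote by $\GG$ the Banach space of functions $G:\Sigma\times(-\infty,0)\to\CC^2$
that vanish for $t\le-1$ and satisfy
\[
\|G\|_\GG:=\sup_N\ \sup_{t'<t<0}h^{-\beta}\|\Delta G_N\|_{(t)}<\infty .
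\]
We write $Y(t)=\int_{-1}^tG$ and
\[
g_N(t)=\frac{\tau}{1+N\sigma(t)},\qquad\tau_N=(\sigma_0N)^{-1/(5\alpha)} .
\]
Note that $N\sigma(t)=1$ when $\tau=\tau_N$.

\begin{lem}\label{le:sum}
(i) Let $F_N$ vanish for $t\le-1$. If $\|\Delta F_N\|_{(t)}\le h^\beta$ whenever
$h\le g_N(t)$, then $\|\Delta F_N\|_{(t)}\lesssim h^\beta$ for all $h$.

(ii) Let $\|G\|_\GG\le1$ and $\tau\le1$. Put $\hat g=g_N(t)$ if $\tau\ge\tau_N$
and $\hat g=\tau_N$ otherwise. Then
\[
\|G_N(t)\|_{(t)}\lesssim\hat g^{\,\beta},\qquad
\|Y_N(t)\|_{(t)}\lesssim\hat g^{\,1+\beta},\qquad
\|G_N(t)\|_0\lesssim\tau_N^\beta .
\]
\end{lem}
\begin{proof}
Let $t_0=t$ and $t_{j+1}=t_j-g_N(t_j)$, and stop on passing $-1$. While
$N\sigma(t_j)\le1$, the steps grow geometrically. Afterwards $N\sigma(t_j)$
increases at each step by an amount between two positive constants. In this
second regime the weight in $\|\cdot\|_{(t)}$ gains a factor $e^{-c}$ per step
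against that in $\|\cdot\|_{(t_j)}$. Splitting $[t',t]$ at the points $t_j$ thus
gives two geometric series, which proves (i).

If $\tau\ge\tau_N$, only the second regime occurs, and
$g_N(t_j)\le(1+Cj)^{1/(5\alpha)}g_N(t)$. Hence
$\|G_N(t)\|_{(t)}\le\sum_je^{-cj}g_N(t_j)^\beta\lesssim g_N(t)^\beta$.
Integrating this bound over the same intervals gives the one for $Y_N$. If
$\tau<\tau_N$, we add the increment over $[-\min(\tau_N,1),t]$. For the last bound
with $\tau\ge\tau_N$, we use $\|G_N\|_0\le e^{-N\sigma}\|G_N\|_{(t)}$ and
$g_N\le\tau=\tau_N(N\sigma)^{1/(5\alpha)}$.
\end{proof}

In particular $G(0)$ and $Y(0)$ exist. Since $\beta/(5\alpha)>4m/5$ and
$(1+\beta)/(5\alpha)>12m/5$, we have
\begin{equation}\label{eq:decay}
\|G_N(t)\|_0\lesssim N^{-80}\|G\|_\GG\quad(t\le0),\qquad
\|Y_N(0)\|_0\lesssim N^{-2m-4}\|G\|_\GG .
\end{equation}
Hence $Y(0)\in C^{2m+3}$. Let $\mathcal J_j$ be a fixed real linear map that
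assigns to the derivatives of order at most $j$ at $s=0$ a trigonometric
polynomial with those derivatives. Set
\[
n_0=(1-\cos s)^{m+1}\gamma'(0)^\perp,\qquad w_0=(1-\cos s)\,\ps X^0(s,0)^\perp .
\]
For a small $r_0>0$ and $\|G\|_\GG<r_0$, we define the motion of the string by
\begin{equation}\label{eq:X}
\begin{gathered}
X=X^0+Y+\chi(t)\,(r_0n_0+a_0+t\,a_1),\qquad V=\pt X,\qquad\nu=\ps X^\perp,\\
a_0=-\mathcal J_{2m+2}Y(0),\qquad a_1=-\mathcal J_1G(0)+c_Gw_0 .
\end{gathered}
\end{equation}
The terms $a_0,a_1$ preserve the degeneracy at $(s,t)=(0,0)$. The number $c_G$ is
fixed by the condition
\begin{equation}\label{eq:flux0}
\langle V,\nu\rangle=0\quad\text{at }t=0 .
\end{equation}
Indeed, $\nu(0)$ does not involve $c_G$, $\langle w_0,\nu(0)\rangle$ stays away
from zero, and $\pt X^0\cdot\ps X^{0\perp}=0$. Therefore $c_G$ is holomorphic in
$G$ and $|c_G|\lesssim r_0$. By Lemma~\ref{le:sum} and \eqref{eq:decay},
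\begin{equation}\label{eq:Xbounds}
\|X-X^0\|_3+\|V-\pt X^0\|_3\lesssim r_0,\qquad
N\|X_N\|_{(t)}+\|V_N\|_{(t)}\lesssim N^{-\beta}.
\end{equation}

\subsection{The fluid sub-problem}
Let $\Omega_+$ and $\Omega_-$ be the parts of $\Omega$ inside and outside
$\gamma(\Sigma)$. In tubular coordinates $(x,n)$ we set
$Ew=\chi_0(n)\int w(x+n\xi)\varpi(\xi)\,d\xi$, where $\chi_0$ is a cut-off and
$\varpi$ a mollifier. Then $Ew$ is supported in a thin collar, $(Ew)\circ\gamma=w$,
and $E$ is bounded from $H^{-1/2}$ to $L^2$, from $H^{1/2}$ to $H^1$ and from
$W^{1,\infty}$ to $W^{1,\infty}$. Take $\omega_\pm\in C_c^\infty(\Omega_\pm)$ with
integral one and support outside the collar, and let $\omega=\omega_+-\omega_-$.

The data are an interface $\gamma+f$ and a velocity $v$, both with values in
$\CC^2$, on a half-line $t\le\bar t$ with $-1<\bar t<0$. They are
\emph{$(\eta_0,M)$-admissible} if $\pt f=v=0$ for $t\le-1$ and
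\begin{equation}\label{eq:adm}
\begin{gathered}
\|f\|_{C^\alpha(W^{1,\infty})}<\eta_0,\\
\|f\|_{L^\infty(H^{3/2})}+\|\pt f\|_{C^\alpha(H^{1/2})}
+\|v\|_{C^\alpha(H^{1/2})}+\|v\|_{C^\beta(H^{-1/4})}<M .
\end{gathered}
\end{equation}
We put $\Psi={\rm id}+Ef$, $J=\det\nabla\Psi$, $A={\rm cof}\,\nabla\Psi$ and
\[
\sT=J^{-1}\nabla u\,A^\top A-\varrho\,u\otimes A^\top(u-\pt\Psi).
\]
A \emph{test field} on $[t',t]$ is a $y\in L^\infty(H^1_0)$ with
$\pt y\in L^\infty(L^{6/5})$ and $A:\nabla y\in\CC\omega$ at each time. We define
\[
\mathfrak F(y)=\varrho\,\Delta(Ju,y)
+\int_{t'}^t\big[(\sT,\nabla y)-\varrho(Ju,\pt y)\big].
\]

\begin{problm}\label{pb:fluid}
Find $u\in L^\infty(H^1_0)\cap C(L^2)$, vanishing for $t\le-1$, such that
$u\circ\gamma=v$, $A:\nabla u\in\CC\omega$, and $\mathfrak F(y)=0$ for every test
field with $y\circ\gamma=0$.
\end{problm}

For real data this is the Navier--Stokes problem on both sides of $\gamma+f$,
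pulled back by $\Psi$. The source $\omega$ absorbs the flux of $v$; it will vanish
for the final solution. The \emph{impulse} of the fluid over $[t',t]$ is
\[
\cI(w)=-\mathfrak F(y),\quad\text{where $y$ is any test field with }y\circ\gamma=w .
\]
It represents $\int_{t'}^t\langle\lambda,w\rangle$.

Given $G$ and a complex shift $\theta$ with $|\theta|<\sigma(\bar t)$, we use the data
\begin{equation}\label{eq:data}
f_\theta=P_t\big(X(\cdot+\theta,t)-X^0(\cdot,t)\big),\qquad
v_\theta=P_tV(\cdot+\theta,t).
\end{equation}
For smooth $w=w(s)$, we let $\langle\Lambda_\theta(t),w\rangle$ be the
corresponding impulse of $P_{\cdot}w$ over $[-1,t]$. We write $\Lambda=\Lambda_0$.

\subsection{The coupling iteration}
Let $0<T\le1/2$, and let $\GG_T$ consist of the $G\in\GG$ that vanish for
$t\le-T$. For $t\ge-T$ we define
\begin{equation}\label{eq:N}
\begin{aligned}
F(t)&=k_2\big(\Lambda(t)-\Lambda(-T)\big)
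+\int_{-T}^t\big(k_1\ps^2(X-\Xr)-\pt^2X^0\big),\\
\Pi(t)&=-\int_{-T}^t\frac{\langle dF,\nu\rangle
+\big(\langle\pt^2X^0,\nu\rangle+\langle V,\pt\nu\rangle\big)dt'}
{\langle\nu,\nu\rangle},\\
\cN(G)(t)&=F(t)+\int_{-T}^t\nu\,d\Pi ,
\end{aligned}
\end{equation}
and we extend these functions by zero to $t<-T$. The Stieltjes integrals are
defined by integration by parts. The scalar $\Pi$ is the impulse of the uniform
pressure jump that conserves the enclosed area. The iteration uses a real
operator $\sM_K$ of finite rank, acting in $s$ only. It approximates the added
mass and is specified in Section~\ref{se:blow}.

\begin{algo}\label{al:it}
Set $G^0=0$. For $n=0,1,\dots$:
\begin{description}
\item[Step 1] Build $X$ from $G^n$ by \eqref{eq:X}, and solve
Problem~\ref{pb:fluid} with the data $(f_0,v_0)$.
\item[Step 2] Compute $\cN(G^n)$ by \eqref{eq:N}.
\item[Step 3] Solve $(I+\sM_K)G^{n+1}=\cN(G^n)+\sM_KG^n$.
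\end{description}
\end{algo}

\section{Analysis of Algorithm~\ref{al:it} and blow-up}\label{se:analysis}

We shall repeatedly use a standard fact: a locally bounded map into a Banach
space is holomorphic if its compositions with a norming family of functionals
are holomorphic.

\subsection{Solvability of the fluid sub-problem}
In this subsection, $C$ depends only on $\Omega$, $\gamma$ and $m$, and $C_M$ also
depends on $M$. Neither depends on $\varrho$ or $\bar t$.

\begin{lem}\label{le:linear}
Let $\cV\subset\cH$ be Hilbert spaces with dense continuous embedding, and let
$\mathcal A:\cV\to\cV'$ be the Riesz map. Let $\varrho>0$ and $a>0$ with
$2a\notin\mathbb N$. Suppose that $g_1\in C^a(\cV')$ and $g_2\in C^{a+1/2}(\cH)$ are
given for $t\le\bar t$ and vanish for $t\le-1$. Then the solution of
$\varrho z'+\mathcal Az=g_1+\varrho^{1/2}g_2'$ that vanishes for $t\le-1$ satisfies
\[
[z]_{a,\cV}+\varrho^{1/2}[z]_{a+1/2,\cH}
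\le C_a\big([g_1]_{a,\cV'}+[g_2]_{a+1/2,\cH}\big),
\]
where $C_a$ depends only on $a$.
\end{lem}
\begin{proof}
Rescaling time reduces the estimate to $\varrho=1$. Extend the data past $\bar t$
by a reflection of high order. The extensions have compact support and
comparable seminorms, and $z$ is bounded. By the spectral theorem, for
$|\xi|\approx2^j$ the operator $(i\xi+\mathcal A)^{-1}$ has norm $O(1)$ from $\cV'$
to $\cV$, $O(2^{-j/2})$ from $\cV'$ to $\cH$ and from $\cH$ to $\cV$, and
$O(2^{-j})$ on $\cH$. Each derivative in $\xi$ gains $2^{-j}$. The corresponding
convolution kernels obey the same bounds in $L^1$. Hence the Littlewood--Paley
blocks in time satisfy
\[
\|z_j\|_{L^\infty(\cV)}+2^{j/2}\|z_j\|_{L^\infty(\cH)}
\le C\big(\|g_{1,j}\|_{L^\infty(\cV')}+2^{j/2}\|g_{2,j}\|_{L^\infty(\cH)}\big).
\]
Multiply by $2^{ja}$ and take the supremum over $j\in\mathbb Z$.
\end{proof}

Let $\cW=\{z\in H^1_0(\Omega)^2:z\circ\gamma=0\}$, with norm $\|\nabla z\|$. Let
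$\cV$ be its divergence free subspace and $\cH$ the closure of $\cV$ in $L^2$. We
use Bogovski\u\i's operator on the Lipschitz domains $\Omega_\pm$. By
\cite[Theorem~2.5]{GHH}, there is a bounded linear map $\cB:L^2(\Omega)\to\cW$,
with continuous extensions, such that
\begin{equation}\label{eq:bog}
\div\cB g=g-\sum_\pm\omega_\pm\int_{\Omega_\pm}g,\qquad
\|\cB g\|_{L^p}\le C\sum_\pm\|g\|_{(W^{1,p'}(\Omega_\pm))'}
\end{equation}
for $p=\frac65$ and $p=2$. In particular $\cB:L^1\to L^{6/5}$ and
$\cB:L^{6/5}\to L^2$. We define
\[
Sz=\cB\big((A-I):\nabla z\big),\qquad R=(I+S)^{-1},\qquad
\cE w=Ew-R\,\cB(A:\nabla Ew).
\]

\begin{lem}\label{le:ops}
If $\eta_0$ is small, then for $(\eta_0,M)$-admissible data:
\begin{itemize}
\item[(a)] $R$ maps $\cV$ onto $\{y\in\cW:A:\nabla y=0\}$. Moreover,
$(\cE w)\circ\gamma=w$ and
$A:\nabla\cE w=\langle w,\partial_x(\gamma+f)^\perp\rangle\,\omega$.
\item[(b)] $\|R-I\|_{C^\alpha(\cL(B))}\le C\eta_0$ for $B=\cW,L^2,L^{6/5}$, and
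$\|\cE\|_{C^\alpha(\cL(H^{1/2},H^1))}\le C$.
\item[(c)] $\|\pt R\|_{C^\alpha(\cL(\cW,L^{6/5}))}
+\|\pt\cE\|_{C^\alpha(\cL(H^{1/2},L^{6/5}))}\le C_M$.
\item[(d)] $\|\cE w\|\le C_M\|w\|_{-1/4}$.
\item[(e)] $\|\Delta J\|_{L^3}+\|\Delta R\|_{\cW\to L^2}
+\|\Delta R\|_{L^2\to L^{6/5}}+\|\Delta\cE\|_{H^{1/2}\to L^2}\le C_Mh^{2/3}$.
\end{itemize}
\end{lem}
\begin{proof}
By Piola's identity, $(A-I):\nabla z=\div((A-I)^\top z)$. For $z\in\cW$ this has
mean zero on $\Omega_\pm$, so $\div(z+Sz)=A:\nabla z$. Moreover, \eqref{eq:bog}
gives $\|Sz\|_{L^p}\le C\|(A-I)^\top z\|_{L^p}$. Since
$\|A-I\|_{C^\alpha(L^\infty)}\le C\eta_0$, a Neumann series gives (a) and (b).

Next, $\pt A$ is bounded in $C^\alpha(L^2)$. Together with $\pt R=-R(\pt S)R$ and
$\cB:L^1\to L^{6/5}$, this gives (c). Interpolation between $L^2$ and $L^\infty$
gives $\|\Delta A\|_{L^3}\le C_Mh^{2/3}$. Then (e) follows from
$\Delta R=-R(t)(\Delta S)R(t')$, from $\cB:L^{6/5}\to L^2$ and from
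$\|(\Delta S)z\|_{L^{6/5}}\le C\|\Delta A\|_{L^3}\|z\|$.

For (d), let $\xi\in H^1(\Omega_\pm)$. Then
\[
\int_{\Omega_\pm}\xi\,A:\nabla Ew=-\int_{\Omega_\pm}A^\top Ew\cdot\nabla\xi
\pm\big\langle w,(\xi\circ\gamma)\,\partial_x(\gamma+f)^\perp\big\rangle .
\]
The product of two functions of $H^{1/2}(\Sigma)$ lies in $H^{1/4}(\Sigma)$, so
\eqref{eq:bog} applies.
\end{proof}

\begin{lem}\label{le:fluid}
There is $\eta_0>0$, and for each $M$ there is $\varrho_0\in(0,1)$, such that the
following holds for $\varrho\le\varrho_0$. For $(\eta_0,M)$-admissible data,
Problem~\ref{pb:fluid} has a solution $u=\cE v+Rz$, with $z(t)\in\cV$, which
depends holomorphically on the data and satisfies
\begin{equation}\label{eq:ubound}
[\nabla u]_{\alpha,L^2}+[\nabla z]_{\alpha,L^2}
+\varrho^{1/2}\big([z]_{\beta,L^2}+[Ju]_{\beta,L^2}\big)\le C_M .
\end{equation}
It is compatible with restriction to smaller $\bar t$. For real data it is real,
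and it is the only solution. For $w\in C^1([t',t];H^{1/2})$,
\begin{equation}\label{eq:imp}
\begin{gathered}
\cI(w)=\int_{t'}^t\langle\lambda^\flat,w\rangle
-\varrho\big(\Delta(Ju),\cE(t)w(t)\big)+\mathcal R(w),\\
|\mathcal R(w)|\le C_M\Big(h^\beta\int_{t'}^t\|\pt w\|_0
+h^{1+\alpha}\sup_{[t',t]}\|w\|_{1/2}\Big).
\end{gathered}
\end{equation}
Here $\lambda^\flat$ vanishes for $t\le-1$, is holomorphic in the data, and is
bounded by $C_M$ in $C^\alpha(H^{-1/2})$.
\end{lem}
\begin{proof}
By Lemma~\ref{le:ops}(a), the constraints on $u$ mean that $u=\cE v+Rz$ with
$z(t)\in\cV$. The test fields with zero trace are the $Ry$ with
$y\in L^\infty(\cV)$ and $\pt y\in L^\infty(L^{6/5})$. By mollification in time and
density, it suffices to take $y$ independent of $t$. The problem then reads
$\varrho z'+\mathcal Az=g_1+\varrho^{1/2}g_2'$, where
\[
\begin{aligned}
g_1(y)&=(\nabla z,\nabla y)-(\sT,\nabla Ry)+\varrho(Ju,(\pt R)y),\\
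(g_2,y)&=\varrho^{1/2}\big[(z,y)-(Ju,Ry)\big].
\end{aligned}
\]
Let $|z|=[\nabla z]_\alpha+\varrho^{1/2}[z]_\beta$, which also bounds
$\sup_t\|\nabla z\|$. We claim that
\[
[g_1]_{\alpha,\cV'}+[g_2]_{\beta,\cH}
\le C\eta_0|z|+C_M+C_M\varrho^{1/2}(1+|z|)^2 .
\]
For $g_1$, this follows from (b), (c) and $H^1\subset L^6$. In $\Delta g_2$, the
increment $\Delta z$ is multiplied by $I-R^\top JR$, which is $O(\eta_0)$ on $L^2$.
The increment $\Delta v$ is controlled by (d). All other increments are
$O(h^{2/3})$ by (e), and $\beta<2/3$.

In the same way, the Lipschitz constant of $z\mapsto(g_1,g_2)$ is at most
$C\eta_0+C_M\varrho^{1/2}(1+|z|)$. We choose $\eta_0$ and then $\varrho_0$ small.
Lemma~\ref{le:linear} then gives a contraction on a ball of radius $C_M$. Its
iterates are holomorphic in the data and causal, and they converge uniformly.
The bound on $Ju$ follows from (d) and (e).

For real data, the difference of two solutions is $Rz$ with $z\in L^\infty(\cV)$.
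The form $(JR\,\cdot,R\,\cdot)$ is symmetric, coercive on $\cH$, and Lipschitz in
time as a form on $\cV$. Friedrichs' mollification argument therefore justifies
testing with $z$. Apart from the time derivative and the coercive viscous term,
all terms are bounded by a multiple of $\|Rz\|_{L^6}\|\nabla z\|$, hence of
$\|z\|^{1/3}\|\nabla z\|^{5/3}$. Young's and Gronwall's inequalities give $z=0$.

Finally, $\cI(w)=-\mathfrak F(\cE w)$. This is \eqref{eq:imp} with
\[
\langle\lambda^\flat,w\rangle=-(\sT,\nabla\cE w),\qquad
\mathcal R(w)=\varrho\int_{t'}^t\big(Ju-(Ju)(t'),\ \cE\pt w+(\pt\cE)w\big).
\]
The increments of $Ju$ are $O(\varrho^{-1/2}h^\beta)$ in $L^2$ and $O(h^\alpha)$ in
$L^6$, so (c) and (d) bound $\mathcal R$.
\end{proof}

We fix $\eta_0$, taking it so small that also $|\nabla\Psi-I|\le\frac12$ and
$\|I-R^\top JR\|_{\cL(L^2)}\le\frac12$.

\subsection{Estimates of the interface data}
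The next lemma shows that the fluid sees uniformly admissible data up to the
singular time.

\begin{lem}\label{le:data}
If $\sigma_0$ and then $r_0$ are small, there is $M$ with the following property.
For all $\bar t\in(-1,0)$, $|\theta|<\sigma(\bar t)$ and $\|G\|_\GG<r_0$, the data
\eqref{eq:data} are $(\eta_0,M)$-admissible on $t\le\bar t$. They depend
holomorphically on $(G,\theta)$.
\end{lem}
\begin{proof}
Holomorphy is clear at each fixed time, so it suffices to prove \eqref{eq:adm}.
Let $\bar\sigma=\sigma(\bar t)$, and call $N$ \emph{low} if $N\bar\sigma\le1$. We
split $X=X^{\rm reg}+\sum_NZ_N$, where
\[
\begin{gathered}
Z_N=Y_N-\chi\,\big(Y_N(0)+tG_N(0)\big)\ \text{ for low }N,\qquad
Z_N=Y_N\ \text{ otherwise},\\
X^{\rm reg}=X^0+\chi\,(r_0n_0+\bar a_0+t\,\bar a_1),\\
\bar a_0=a_0+\sum_{N\text{ low}}Y_N(0),\qquad
\bar a_1=a_1+\sum_{N\text{ low}}G_N(0).
\end{gathered}
\]
It is enough to consider $-1\le t'<t\le\bar t$ with $h\le\tau$. Longer intervals
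are split at the times $2^jt$, and the resulting bounds sum geometrically.

\smallskip\noindent\emph{The regular part.}
By \eqref{eq:decay}, $\bar a_0$ and $\bar a_1$ are $O(r_0)$ in $C^{2m+3}$ and
$C^3$, respectively, on the strip $|{\rm Im}\,s|\le\bar\sigma$. By the choice of
$a_0$ and $a_1$, their first derivatives at the origin are tails of the series in
$N$. Therefore
\[
|\bar a_0^{(j)}(0)|\lesssim r_0\bar\sigma^{2m+3-j}\quad(j\le2m+2),\qquad
|\bar a_1^{(j)}(0)|\lesssim r_0\bar\sigma^{2-j}\quad(j\le1).
\]
We have $|\theta|<\bar\sigma\le\sigma_0\delta^{5/4}$. By Taylor's formula,
$(X^{\rm reg}-X^0)(\cdot+\theta)$ is $O(r_0)$ in $\cS^{2m+2}$. Moreover,
$X^0(\cdot+\theta)-X^0=\theta\int_0^1\ps X^0(\cdot+\xi\theta)\,d\xi$, and the
integral is bounded in $\cS^{2m}$. Hence $\Phi=X^{\rm reg}(\cdot+\theta)-X^0$
satisfies
\[
\|\Phi\|_{\cS^{2m+5/4}}\le\eta_1:=C_0\sigma_0+O(r_0),
\]
with $C_0$ independent of $\sigma_0$. By \eqref{eq:symb},
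\[
q^{-1}\ps\Phi\in\cS^{1/4},\qquad q^{-1}\ps D\Phi\in\cS^{1/4-2m},\qquad
D^2\Phi\in\cS^{5/4-2m}.
\]
Functions in $\cS^{1/4}$ are bounded in $W^{1,5/4}\subset H^{1/2}$, and
$\delta^{1/4-2m}\le\tau^{\alpha-1}$. Thus \eqref{eq:chain} and Lemma~\ref{le:P} give
\[
\begin{aligned}
\|P_t\Phi\|_{W^{1,\infty}}+\|P_t\Phi\|_{3/2}&\le C\eta_1,\\
\|\pt P_t\Phi\|_{W^{1,\infty}}+\|\pt^2P_t\Phi\|_{1/2}&\le C\eta_1\tau^{\alpha-1},
\end{aligned}
\]
with $C$ independent of $\sigma_0$. The velocity $W=\pt X^0+\pt\Phi$ lies in
$\cS^1$, so $DW\in\cS^{1-2m}$ and
\[
\|\pt P_tW\|_{1/2}\lesssim\|DW\|_1\lesssim\tau^{2\alpha-1},\qquad
\|\pt P_tW\|_0\lesssim\tau^{6\alpha-1/2}\le\tau^{\beta-1}.
\]
Integration in time gives all the bounds in \eqref{eq:adm} for this part, the
first one with the constant $C\eta_1$.

\smallskip\noindent\emph{The blocks.}
Let $Z=r_0^{-1}Z_N(\cdot+\theta)$. We claim that
\begin{equation}\label{eq:atom}
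\|Z\|_0\lesssim g_N^{1+\beta},\qquad\|\pt Z\|_0\lesssim g_N^\beta,\qquad
\|\Delta\pt Z\|_0\lesssim h^\beta .
\end{equation}
The last bound follows from the definition of $\GG$. For the others there are
three cases. If $\tau\le\min(\tau_N,\frac12)$, then $N$ is low, $g_N\approx\tau$,
and $Z_N$ is the Taylor remainder of $Y_N$ at $t=0$. If $\tau\ge\tau_N$, we apply
Lemma~\ref{le:sum}(ii) to each term of $Z_N$, using
$\tau_N^\beta\le\tau^\beta(N\sigma)^{-2}$. If $\frac12\le\tau\le\tau_N$, then
$g_N\approx1$ and the claim is immediate.

We now use $g_N\le\tau/(N\sigma)$, Bernstein's inequality
$\|w_N\|_{L^\infty}+\|w_N\|_{1/2}\lesssim N^{1/2}\|w_N\|_0$, and
\[
|\pt^i\ps^jq^{-1}|+|\pt^i\ps^j\zeta|\lesssim\tau^{-1-i}\sigma^{-j}.
\]
Set $L=\sigma^{-5}\tau^\beta N^{-\alpha}$. From \eqref{eq:chain} and
\eqref{eq:atom} we obtain
\[
\begin{aligned}
\|P_tZ\|_{W^{1,\infty}}+\|P_tZ\|_{3/2}+\|P_t\pt Z\|_{1/2}
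+\|P_t(\zeta\ps Z)\|_{1/2}&\lesssim L,\\
\|\pt P_tZ\|_{W^{1,\infty}}+\|P_t(\zeta\ps\pt Z)\|_{1/2}
+\|\pt P_t(\zeta\ps Z)\|_{1/2}&\lesssim LN/\tau,\\
\|\Delta\pt Z\|_{1/2}&\lesssim L(Nh/\tau)^\beta .
\end{aligned}
\]
Write $\Delta(P\pt Z)=P_{t'}\Delta\pt Z+(\Delta P)\pt Z(t)$, and recall that
$\pt P_tZ=P_t\pt Z-P_t(\zeta\ps Z)$. The increments of $PZ$ in $W^{1,\infty}$, and
of $P\pt Z$ and $\pt PZ$ in $H^{1/2}$, are then
$O\big(L\min(1,Nh/\tau)^\beta\big)$. Summing over dyadic $N$ gives
\[
\sum_NL\lesssim1,\qquad
\sum_NL\min(1,Nh/\tau)^\beta\lesssim\sigma^{-5}\tau^{1/2}h^\alpha\lesssim h^\alpha .
\]
Finally, the same splitting and Lemma~\ref{le:P} give
\[
\|\Delta(P\pt Z)\|_{-1/4}\lesssim N^{-1/4}h^\beta
+\sigma^{-1}(\tau/N)^\beta\min(1,Nh\tau^{-1/2}).
\]
The sum over $N$ is $\lesssim(1+\sigma^{-1}\tau^{\beta/2})h^\beta\lesssim h^\beta$.
Hence the blocks contribute $O(r_0)$ to every norm in \eqref{eq:adm}. Choosing
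$\sigma_0$ and then $r_0$ small completes the proof.
\end{proof}

\subsection{Estimates of the Lagrange multiplier}
We now fix $\sigma_0$, $r_0$, $M$ and $\varrho\le\varrho_0$, and thereby $k_1$ and
$k_2$. From here on, constants may depend on them. All estimates are uniform for
$\|G\|_\GG<r_0$. The first lemma expresses that the fluid does not see the labels
of the particles.

\begin{lem}\label{le:shift}
For $|\theta|<\sigma(t)$ we have $\Lambda_\theta(t)=\Lambda(\cdot+\theta,t)$.
\end{lem}
\begin{proof}
We have to show that
$\langle\Lambda_\theta,w(\cdot+\theta)\rangle=\langle\Lambda,w\rangle$ for
trigonometric polynomials $w$. Both sides are holomorphic in $(G,\theta)$, so we
may take $G$ and $\theta$ real. Then $\Psi_\theta$ and $\Psi_0$ are diffeomorphisms
of $\Omega$. They are $C^1$ in time, equal the identity outside the collar, and map
$\gamma(\Sigma)$ onto the same curve $X(\Sigma,t)$. After the change of variables
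$\Psi$, the functional $\mathfrak F$ becomes
\[
\varrho\,\Delta(u,y)+\int_{t'}^t\big[(\nabla u,\nabla y)
-\varrho(u,\pt y+u\cdot\nabla y)\big].
\]
The constraints become $u\circ X=V$ and $\div u\in\CC\omega$. None of this involves
$\theta$. Hence $u_\theta\circ\Psi_\theta^{-1}\circ\Psi_0$ solves
Problem~\ref{pb:fluid} for the data $(f_0,v_0)$, and it equals $u_0$ by
uniqueness. Both impulses are therefore computed from the same flow, with test
fields satisfying $y\circ X=w$.
\end{proof}

\begin{lem}\label{le:high}
For $-1\le t'<t<0$ and $h\le g_N(t)$,
\[
\|\Delta\Lambda_N\|_{(t)}\lesssim(N^{-1/4}+\tau^{1/4})\,h^\beta .
\]
\end{lem}
\begin{proof}
Let $w=w_N$ with $\|w\|_0=1$. Note that $hN\le\tau/\sigma$. By
\eqref{eq:ubound}, \eqref{eq:imp}, Lemma~\ref{le:ops}(d) and Lemma~\ref{le:P}, for
$|\theta|<\sigma(t)$ we have
\begin{equation}\label{eq:rem}
\begin{aligned}
\Big|\langle\Delta\Lambda_\theta,w\rangle
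-\int_{t'}^t\langle\lambda^\flat_\theta,Pw\rangle\Big|
&\lesssim h^\beta\big(N^{-1/4}+hN\tau^{-1/2}+(hN)^{1/2}\big)\\
&\lesssim(N^{-1/4}+\tau^{1/4})h^\beta .
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Case $N\sigma(t)\le2$.}
The norms $\|\cdot\|_{(t)}$ and $\|\cdot\|_0$ are equivalent on the block, and we
take $\theta=0$. The integral in \eqref{eq:rem} is $O(hN^{1/2})$, and
$hN^{1/2}\lesssim h^\beta\tau^{1-\beta}\sigma^{-1/2}\lesssim\tau^{1/4}h^\beta$.

\smallskip\noindent\emph{Case $N\sigma(t)>2$.}
We take $\theta=\pm i(\sigma(t)-1/N)$. Since $|\sigma'|$ is bounded below on
$[-1,0)$, we have $\sigma(\bar t)-|\theta|\gtrsim N^{-1}+t-\bar t$ for
$-1<\bar t\le t$. Cauchy's estimate in $\theta$ then gives
\[
[\partial_\theta\lambda^\flat_\theta]_{\alpha,H^{-1/2}}
\lesssim(N^{-1}+t-\bar t)^{-1}\quad\text{on }(-\infty,\bar t\,].
\]
Starting from any time in $[t',t]$, we go back to $-1$ in steps of length $2^j/N$
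and add the increments. This yields
\[
\|\partial_\theta\lambda^\flat_\theta\|_{-1/2}
\lesssim\sum_{j\ge0}(2^j/N)^{\alpha-1}\lesssim N^{1-\alpha}.
\]
Cauchy's estimate also applies to \eqref{eq:rem}, at the cost of a factor $N$. Hence
\[
|\langle\partial_\theta\Delta\Lambda_\theta,w\rangle|
\lesssim Nh^\beta\big((hN)^{1-\beta}+N^{-1/4}+\tau^{1/4}\big),
\]
and $(hN)^{1-\beta}\lesssim\tau^{1/4}$. By Lemma~\ref{le:shift},
$\partial_\theta\Lambda_\theta=(\ps\Lambda)(\cdot+\theta)$. The supremum of the
left-hand side over $w$ and over both signs thus controls
$N\|\Delta\Lambda_N\|_{(t)}$.
\end{proof}

The low frequencies are not small, and the next lemma identifies them as added
mass. Let $B$ be the space with norm $\|w\|_B=\sup_N\|w_N\|_0$, so that
$H^{1/4}\subset B\subset H^{-1/4}$. We write $o(h^\beta)$ for a quantity whose
ratio to $h^\beta$ tends to zero with $T$, uniformly in $G$ and in
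$-T\le t'<t<0$.

\begin{lem}\label{le:added}
There is a bounded holomorphic map $G\mapsto\mathcal M_G\in\cL(H^{-1/4},H^{1/4})$
such that
\[
\|\Delta\Lambda+\mathcal M_G\Delta G\|_B=o(h^\beta).
\]
The operator $\mathcal M_0$ is real, symmetric and non-negative.
\end{lem}
\begin{proof}
Take $\theta=0$. By Lemma~\ref{le:data}, $f(t)$ converges in $W^{1,\infty}$ as
$t\to0$, at the rate $\tau^\alpha$. We denote the limit by $f_*$ and the associated
operators by $J_*,R_*,\cE_*$. Define $\cE^\sharp w=\cE_*w+R_*y_w$, where
$y_w\in\cH$ is determined by
\begin{equation}\label{eq:orth}
(J_*\cE^\sharp w,R_*y)=0\quad\forall y\in\cH .
\end{equation}
This is solvable by a Neumann series. For real data, $\cE^\sharp w$ is the inviscid
flow driven by $w$. We set
\[
\langle\mathcal M_Gw,w'\rangle=\varrho\,(J_*\cE^\sharp P_0w,\cE^\sharp P_0w').
\]
The stated properties of $\mathcal M_G$ follow from Lemma~\ref{le:ops}(d) and
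Lemma~\ref{le:P}.

By Lemmas~\ref{le:high} and~\ref{le:sum}(i), block $N$ of
$\Delta\Lambda+\mathcal M_G\Delta G$ is $O\big((N^{-1/4}+T^{1/4})h^\beta\big)$. It
is therefore enough to test with a fixed trigonometric polynomial $w$. Since
$\int_{-T}^0\|\pt P_tw\|_0\lesssim T^{1/2}\|w\|_1$, formula \eqref{eq:imp} gives
\begin{equation}\label{eq:main}
\langle\Delta\Lambda,w\rangle=-\varrho\big(\Delta(Ju),\cE_*P_0w\big)+o(h^\beta).
\end{equation}

For $y\in\cV$, the equation $\mathfrak F(Ry)=0$ and Lemma~\ref{le:ops}(c) give
$(\Delta(Ju),R(t)y)=O(h)$. Hence $(\Delta(Ju),R_*y)=o(h^\beta)$. By density and
\eqref{eq:ubound}, this holds uniformly for $y$ in any compact subset of $\cH$.
The functions $f_*$ form a precompact set in $W^{1,\infty}$, because for each
fixed $t<0$ the functions $f(t)$ are bounded in $C^2$. The fields $y_{P_0w}$ depend
continuously on $f_*$, so they form a precompact set in $\cH$. We may therefore
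replace $\cE_*$ by $\cE^\sharp$ in \eqref{eq:main}.

Next, Lemma~\ref{le:ops}(b),(e) gives
\[
\Delta(Ju)=J_*\big(\cE(t)\Delta v+R_*\Delta z\big)+o(h^\beta)\quad\text{in }L^2 .
\]
Here $\Delta v=P_t\Delta G+(\Delta P)V(t')+O(h)$ in $L^2(\Sigma)$. By
Lemma~\ref{le:P} and \eqref{eq:Xbounds},
$\|(\Delta P)V(t')\|_0\lesssim h^{1/2+6\alpha}$. Moreover,
\[
\|(\cE(t)P_t-\cE_*P_0)\Delta G\|
\lesssim h^\beta\sum_N\min(N^{-1/4},T^\alpha N)=o(h^\beta).
\]
Hence $\Delta(Ju)=J_*(\cE^\sharp P_0\Delta G+R_*y)+o(h^\beta)$ for some $y\in\cH$.
We insert this in \eqref{eq:main} and use \eqref{eq:orth}.
\end{proof}

\subsection{Regularity and uniqueness}
The iteration will produce a solution of \eqref{eq:weak} in the following sense.
For all divergence free $y\in C^1(I;C_c^\infty(\Omega)^2)$, in the sense of
distributions on the open interval $I$,
\begin{multline}\label{eq:vweak}
\frac d{dt}\Big[\varrho(u,y)+\frac1{k_2}\langle V,y\circ X\rangle\Big]
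+(\nabla u,\nabla y)=\varrho(u,\pt y+u\cdot\nabla y)\\
+\frac1{k_2}\langle V,\pt(y\circ X)\rangle
+\frac{k_1}{k_2}\langle\ps^2(X-\Xr),y\circ X\rangle .
\end{multline}

\begin{lem}\label{le:reg}
Let $X(\cdot,t)$ be embeddings into $\Omega$. Suppose that, locally on $I$,
$X\in C^{1+\beta}(H^j)$ for every $j$ and $u\in L^\infty(H^1_0)\cap C^\beta(L^2)$.
If $\div u=0$, $u\circ X=V$ and \eqref{eq:vweak} holds, then $(u,X)$ is a smooth
solution of Problem~\ref{pb:weak} on $I$.
\end{lem}
\begin{proof}
We work near a time $t_0$, with $X(\cdot,t_0)$ as reference curve and
$\Theta={\rm id}+E(X-X(t_0))$. Let $U=({\rm cof}\,\nabla\Theta)^\top u\circ\Theta$,
and transform the test functions in the same way. Let $\cV_1$ be the divergence
free subspace of $H^1_0(\Omega)^2$. Let $\cH_1$ be its closure in
$L^2(\Omega)\times L^2(\Sigma)$, the second component being the trace. Then
\eqref{eq:vweak} reads
\[
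(\mathfrak m(t)U)'+\mathfrak a(t)U=\mathfrak f(t)\quad\text{in }\cV_1' .
\]
The forms $\mathfrak m$ and $\mathfrak a$ are symmetric and coercive on $\cH_1$ and
$\cV_1$, respectively, and their coefficients involve only spatial derivatives of
$\Theta$. The term $\mathfrak f$ is the sum of the elastic load, a term linear in
$U\in\cH_1$ and a term quadratic in $U\in L^4$. Its coefficients involve at most
one time derivative of $\Theta$.

Let $2a\notin\mathbb N$, and suppose that locally
\begin{equation}\label{eq:ind}
U\in C^a(L^4)\cap C^a(\cH_1),\qquad X\in C^{1+a}(H^j)\ \text{ for all }j .
\end{equation}
This holds for $a=\frac14$, by Ladyzhenskaya's inequality. Then
$\mathfrak f\in C^a(\cV_1')$ and $\mathfrak m,\mathfrak a\in C^{1+a}$. Multiply $U$
by a cut-off supported in an interval of length $l$, freeze $\mathfrak m$ and
$\mathfrak a$ at its centre, and rescale the interval to unit length. This gives
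the equation of Lemma~\ref{le:linear} with $\varrho=1/l$, perturbed by coefficients
that are $O(l)$ in $C^{1+a}$. For small $l$, a Neumann series and uniqueness for
the linear equation give $U\in C^a(\cV_1)\cap C^{a+1/2}(\cH_1)$ locally.

In particular $V\in C^{a+1/2}(L^2(\Sigma))$, while $V$ is bounded in every $H^j$.
By interpolation, \eqref{eq:ind} holds for all exponents below $a+\frac14$. By
induction, $X$ is smooth and $U\in C^\infty(\cV_1)$. De Rham's theorem gives $p$.
Regularity for the stationary Stokes problem with Dirichlet data, applied on each
side to all time derivatives, gives smoothness up to the interface.
\end{proof}

\begin{lem}\label{le:uniq}
Two smooth solutions with the same initial data have the same $u$ and $X$.
\end{lem}
\begin{proof}
It suffices to argue on a short interval. Take the common initial curve as
$\gamma$, and pull back by $\Psi_i={\rm id}+E(X_i-\gamma)$, $i=1,2$. Let
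$e=X_1-X_2$. The coefficients of the two pulled-back systems differ only in the
collar, by $O(\|e\|_1+\|\pt e\|_0)$ in $L^2$. There the pulled-back solutions $u_i$
and $p_i$ have bounded derivatives on each side.

The function $g=A_1:\nabla(u_1-u_2)=(A_2-A_1):\nabla u_2$ has mean zero. Take
$b_0\in C_c^\infty(\Omega)^2$ with $\div b_0=\omega$, and set
\[
b=A_1^{-\top}\Big(\cB g+b_0\int_{\Omega_+}g\Big),\qquad y=u_1-u_2-b .
\]
Then $A_1:\nabla y=0$, $y\circ\gamma=\pt e-b\circ\gamma$, and
\[
\|b\|_{H^1}+\|b\circ\gamma\|_1\lesssim\|e\|_1,\qquad
\|\pt b\|_{H^1}\lesssim\|e\|_1+\|\pt e\|_{1/2}\lesssim\|e\|_1+\|\nabla y\| .
\]
We eliminate $\lambda$ from \eqref{eq:weak} and test the difference of the two
systems with $y$. The difference of the pressures drops out. By Ladyzhenskaya's
and Young's inequalities, the quantity
\[
\mathbf E=\varrho(J_1y,y)+k_2^{-1}\big(\|y\circ\gamma\|_0^2
+k_1\|\ps e\|_0^2\big)+\|e\|_0^2
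\]
satisfies $\mathbf E'+c\|\nabla y\|^2\lesssim\mathbf E$. It vanishes initially, so
it vanishes identically.
\end{proof}

\subsection{Finite-time blow-up}\label{se:blow}
We can now prove the main result.

\begin{thm}\label{th:main}
Let $\rf,\rs,\mu,\kappa>0$, let $\Omega\subset\RE^2$ be a bounded Lipschitz domain,
and let $\bar X:\Sigma\to\Omega$ be any $C^1$ embedding. For all $\varepsilon>0$
and $\ell\in(0,1)$, there are $T_*\in(0,\varepsilon)$ and a smooth solution of
Problem~\ref{pb:coupled} on $[0,T_*)$ with
\begin{equation}\label{eq:close}
\|u(0)\|_{H^1(\Omega)}+\|\pt X(0)\|_1+\|X(0)-\bar X\|_1<\varepsilon ,
\end{equation}
which has the following properties as $t\to T_*$.
\begin{itemize}
\item[(i)] $|\ps X(0,t)|\approx T_*-t$ and
$\|\nabla u(t)\|_{L^\infty}\gtrsim(T_*-t)^{-1}$.
\item[(ii)] $\|u(t)\|_{C^\ell(\Omega)}\to\infty$ and
$\|u(t)\|_{H^{1+\ell}(\Omega)}\to\infty$.
\item[(iii)] The $C^\ell$ seminorm of the unit tangent on $\Sigma(t)$ tends to
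infinity. So does the maximal curvature.
\item[(iv)] $u$ stays bounded in $H^1(\Omega)$, and $X,\pt X$ stay bounded in
$C^2(\Sigma)$. The curves $\Sigma(t)$ are images of a fixed curve under uniformly
bi-Lipschitz maps of $\Omega$, so there is no self-contact and no contact with
$\partial\Omega$.
\end{itemize}
No smooth solution with these initial data exists on $[0,T_*]$.
\end{thm}
\begin{proof}
\emph{Choice of the parameters.}
Replacing $s$ by $-s$ if necessary, we assume that $\bar X$ is counterclockwise.
Take $m\ge100$ with $(2m+1)\ell>1$, and an analytic embedding $\gamma$ close to
$\bar X$ in $C^1$. Take $q_0=c_n(1-\cos^{2n}(s/2))^m$, normalized to have mean one.
As $n\to\infty$, $q_0\to1$ in $L^2$, so we can arrange
$\|\gamma\circ\varphi_0-\bar X\|_1<\varepsilon/4$.

Fix $\sigma_0,r_0,M$ by Lemma~\ref{le:data}. By \eqref{eq:Xbounds} and
$\ps\pt X^0(0,t)=-\gamma'(0)$ for $t\ge-\frac12$, we can take $r_0$ so small that,
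for these $t$,
\begin{equation}\label{eq:r0}
\|X-X^0\|_1<\varepsilon/4,\qquad|\ps V(0,t)|\ge|\gamma'(0)|/2,\qquad
|\langle\nu,\nu\rangle|\gtrsim1 .
\end{equation}
The bounds on $\|u\|_{H^1}$ and $\|V\|_1$ do not depend on $\varrho$. We take
$\vartheta$ in \eqref{eq:scale} so large that $\varrho\le\varrho_0$ and that the
physical velocities contribute less than $\varepsilon/4$ to \eqref{eq:close}.

\smallskip\noindent\emph{Bounds on $\cN$.}
Let $G\in\GG_T$ with $\|G\|_\GG<r_0$, and let $h\le g_N(t)$. By
\eqref{eq:Xbounds}, the integral in the definition of $F$ contributes
$O(hN^{1-\beta})=O(T^{1/4}h^\beta)$ to $\|\Delta F_N\|_{(t)}$. With
Lemmas~\ref{le:high} and~\ref{le:sum}(i), we obtain for all $h$
\[
\|\Delta F_N\|_{(t)}\lesssim(N^{-1/4}+T^{1/4})h^\beta .
\]
Since $\nu$ and $\pt\nu$ are bounded in $H^2$, integration by parts gives
\[
\Delta\Pi=-\frac{\langle\Delta F,\nu(0)\rangle}{\langle\nu(0),\nu(0)\rangle}
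+o(h^\beta),\qquad[\Pi]_\beta\lesssim1 .
\]
Moreover,
\[
\int_{t'}^t\nu\,d\Pi=\nu(t)\Delta\Pi-\int_{t'}^t\big(\Pi-\Pi(t')\big)\pt\nu .
\]
In $L^2$ this equals $\nu(0)\Delta\Pi+o(h^\beta)$. By \eqref{eq:Xbounds}, its block
$N$ is $O(N^{-\beta}h^\beta)$ in $\|\cdot\|_{(t)}$ when $h\le g_N(t)$. We set
\[
\sQ_Gw=w-\frac{\langle w,\nu(0)\rangle}{\langle\nu(0),\nu(0)\rangle}\,\nu(0),
\qquad\sM[G]=k_2\sQ_G\mathcal M_G .
\]
Lemmas~\ref{le:sum}(i) and~\ref{le:added} then yield
\begin{equation}\label{eq:Nbounds}
\begin{gathered}
\|\Delta\cN(G)_N\|_{(t)}\lesssim(N^{-1/4}+T^{1/4})h^\beta,\\
\|\Delta\cN(G)+\sM[G]\Delta G\|_B=o(h^\beta).
\end{gathered}
\end{equation}
In particular $\cN$ is holomorphic with values in $\GG_T$.

\smallskip\noindent\emph{Convergence of Algorithm~\ref{al:it}.}
The operators $\sM[G]:B\to H^{1/4}$ are bounded and holomorphic in $G$. By
Schwarz's lemma, $\|\sM[G]-\sM[0]\|_{\cL(B)}\lesssim\|G\|_\GG$. The operator
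$\sM[0]$ is compact on $B$. If $w+\sM[0]w=0$, then $w\in L^2$ and $w=\sQ_0w$. Since
$\sQ_0$ is an orthogonal projection,
\[
\|w\|_0^2+k_2\langle\mathcal M_0w,\bar w\rangle=0,
\]
so $w=0$. Thus $I+\sM[0]$ is invertible on $B$, whatever the density ratio.

For dyadic $K$, define $\sM_Kw=\sum_{N<K}(\sM[0]w)_N$. Then $\sM_K\to\sM[0]$ in
$\cL(B)$, so $(I+\sM_K)^{-1}$ is uniformly bounded on $B$ for large $K$. Suppose
that $K\sigma(-T)\le1$. Then $\|\cdot\|_{(t)}\le e\|\cdot\|_0$ on the range of
$\sM_K$ for $t\ge-T$. Hence $(I+\sM_K)^{-1}=I-\sM_K(I+\sM_K)^{-1}$ is also
uniformly bounded on $\GG_T$.

We use the first bound in \eqref{eq:Nbounds} for $N\ge K$ and the second for
$N<K$. For $\|G\|_\GG<r\le r_0$, this gives
\[
\big\|(I+\sM_K)^{-1}\big(\cN(G)+\sM_KG\big)\big\|_\GG
\le C\big(r^2+K^{-1/4}+o(1)\big)\quad\text{as }T\to0,
\]
with $C$ independent of $r$, $K$ and $T$. We choose $r$, then $K$, then $T$, so that
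the right-hand side is at most $r/8$. By Cauchy's estimate, the map
$G^n\mapsto G^{n+1}$ has Lipschitz constant at most $\frac14$ on the ball of radius
$r/2$. It preserves real functions. Hence $G^n$ converges to a real $G=\cN(G)$, and
this holds for every sufficiently small $T$.

\smallskip\noindent\emph{The limit is a smooth solution.}
On $(-T,0)$, formulas \eqref{eq:X} and \eqref{eq:N} give
\begin{equation}\label{eq:dV}
dV=k_1\ps^2(X-\Xr)\,dt+k_2\,d\Lambda+\nu\,d\Pi .
\end{equation}
By the definition of $\Pi$, the flux $\langle V,\nu\rangle$ is constant there. It
vanishes by \eqref{eq:flux0}. From now on $u$ denotes the solution of
Problem~\ref{pb:fluid} composed with $\Psi^{-1}$. By Lemma~\ref{le:ops}(a) it is
divergence free, and $u\circ X=V$.

Let $y$ be as in \eqref{eq:vweak}. Then $\langle\nu,y\circ X\rangle=0$. The identity
$\int\langle d\Lambda,w\rangle=\cI(Pw)$ holds for products $w=w_1(t)w_2(s)$, and by
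density for $w=y\circ X$. Thus
$\int\langle d\Lambda,y\circ X\rangle=-\mathfrak F(y\circ\Psi)$. Testing
\eqref{eq:dV} with $y\circ X$ therefore gives \eqref{eq:vweak}.

For $t<0$, $X$ is locally $C^{1+\beta}$ in time with values in analytic functions,
and $\Psi$ is $C^1$ in time. Together with \eqref{eq:ubound}, this verifies the
hypotheses of Lemma~\ref{le:reg}, so the solution is smooth on $(-T,0)$. We take
$-T/2$ as the initial time and return to physical units. Then $T_*=\vartheta T/2$.
For small $T$ we have $T_*<\varepsilon$ and \eqref{eq:close}.

\smallskip\noindent\emph{The singularity.}
Property (iv) follows from \eqref{eq:Xbounds}, \eqref{eq:ubound} and
$|\nabla\Psi-I|\le\frac12$. Since $X=\Psi\circ\gamma\circ\varphi$, we have
$|\ps X|\approx q\approx\tau+s^{2m}$. With $\ps V=(\nabla u)\ps X$ and
\eqref{eq:r0}, this gives (i). At $s=\tau^{1/(2m)}$, for small $\tau$,
\[
\frac{|V(s,t)-V(0,t)|}{|X(s,t)-X(0,t)|^\ell}\gtrsim s^{1-(2m+1)\ell}\to\infty .
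\]
Since $H^{1+\ell}(\Omega)\subset C^\ell(\Omega)$, this is (ii).

For (iii), the choice of $a_0$ and the regularity $Y(0)\in C^{2m+3}$ give
\[
\ps X(s,0)=c_1s^{2m}\gamma'(0)+c_2r_0s^{2m+1}\gamma'(0)^\perp+O(s^{2m+2}),
\qquad c_1,c_2>0 .
\]
At $t=0$, the unit tangents at the labels $s$ and $-s$ thus differ by an amount
comparable to $s$, while the two points are at a distance comparable to
$s^{2m+1}$. Since $X(t)\to X(0)$ in $C^1$, the lower limit of the $C^\ell$ seminorm
is $\gtrsim s^{1-(2m+1)\ell}$ for every small $s>0$. It is therefore infinite. By
(iv), a bound on the curvature would bound this seminorm, which proves (iii).

The last assertion follows from (i) and Lemma~\ref{le:uniq}.
\end{proof}

\begin{remark}
The mass of the string is essential to the construction, and
Theorem~\ref{th:main} says nothing about $\rs=0$. The data are close to
$\bar X$ in $H^1$ but not in $C^1$. They satisfy finitely many conditions, encoded
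in $a_0$ and $a_1$, and we do not claim that the singularity is stable. The proof
also relies on the linear elastic law, which allows total compression at finite
energy.
\end{remark}

\section{Consequences for finite element approximations}\label{se:num}

Theorem~\ref{th:main} covers the benchmarks of \cite{AFG}: an ellipse or a circle
at rest in the unit square, with $\rf=\rs=\mu=1$ and $\kappa=2$. For each
$\ell>0$, smooth perturbations of these data that are arbitrarily small in the
energy norm lead to solutions with $u\notin H^1(0,T_*;H^{1+\ell})$. This does not
affect the error estimates of \cite{AFG}, which concern a fixed interface. It shows
that, for a moving interface, their regularity hypothesis cannot be deduced from
the smoothness of the data or from energy stability.

The loss of regularity also limits the accuracy of every method based on fixed
uniform meshes. Let $\Omega$ be a polygon. Let $\mathbf V_j\subset H^1_0(\Omega)^2$
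be the continuous piecewise polynomials of a fixed degree on the $j$-th uniform
refinement of a triangulation, with mesh size $h_{\rm f}\approx2^{-j}$.

\begin{thm}\label{th:rate}
Let $\ell\in(0,1)$, and let $u$ be given by Theorem~\ref{th:main} with $\ell/2$ in
place of $\ell$. For both $\mathbf B=H^1(\Omega)$ and $\mathbf B=L^\infty(\Omega)$,
\[
\limsup_{j\to\infty}\ h_{\rm f}^{-\ell}\sup_{0\le t<T_*}\
\inf_{v\in\mathbf V_j}\|u(t)-v\|_{\mathbf B}=\infty .
\]
\end{thm}
\begin{proof}
Suppose not. Then there are $v_j(t)\in\mathbf V_j$ with
$\|u-v_j\|_{\mathbf B}\lesssim2^{-j\ell}$ for $j\ge j_0\ge1$, uniformly in $t$. The
differences $d_j=v_{j+1}-v_j\in\mathbf V_{j+1}$ satisfy
$\|d_j\|_{L^\infty}\lesssim j^{1/2}2^{-j\ell}$; for $\mathbf B=H^1$ this uses the
discrete Sobolev inequality. The inverse inequality gives
$\|d_j\|_{C^{\ell/2}}\lesssim j^{1/2}2^{-j\ell/2}$. Moreover, $v_{j_0}$ is bounded,
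by Theorem~\ref{th:main}(iv). Hence $u=v_{j_0}+\sum_{j\ge j_0}d_j$ is bounded in
$C^{\ell/2}$ on $[0,T_*)$, which contradicts Theorem~\ref{th:main}(ii).
\end{proof}

Thus no positive order of convergence in these norms, uniform in time, holds for
all smooth data. Theorem~\ref{th:rate} does not exclude convergence in the weaker
energy norm. We leave open how the solution continues past $T_*$, and whether the
schemes of \cite{AFG} select a continuation.

\end{document}
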